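\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Dio}{\mathcal D}
\newcommand{\bD}{\mathbf D}
\newcommand{\be}{\mathbf e}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fT}{\mathfrak T}
\newcommand{\Dcr}{D_{\mathrm{cris}}}
\newcommand{\rhobar}{\overline\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
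\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\title{The $p$-adic closure of the infinite fern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $p$-adic closure of the crystalline points in the space of representations $G_{\Qp}\to\GL_2(\Zp)$ has positive Haar measure and empty interior. We prove the same for the closure of the modular points in the global space of Gouv\^ea and Mazur. At a generic crystalline point the closure is asymptotic in measure to the set on which an explicit quadratic form is a square. The results hold for every prime and need no residual hypothesis.
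\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and let $\mathcal X$ be the compact space of continuous homomorphisms $\rho:G_{\Qp}\to\GL_2(\Zp)$. It consists of the $\Qp$-points of finitely many framed deformation spaces $\fX^\square_{\rhobar}$. Near a point with $H^2(G_{\Qp},\ad\rho[1/p])=0$ it is a $p$-adic manifold of dimension $8$. A subset has \emph{positive measure} if it has positive Haar measure in some chart of this manifold.

\begin{theorem}\label{intro1}
Let $\cZ\subset\mathcal X$ be the closure, in the $p$-adic topology, of the set of crystalline points with distinct Hodge--Tate weights. Every non-empty open subset of $\cZ$ has positive measure, and $\cZ$ is nowhere dense in $\mathcal X$.
\end{theorem}

In particular, a positive proportion of all two-dimensional representations over $\Zp$ are congruent to crystalline ones modulo every power of $p$. The infinite fern itself cannot account for this. It is a countable union of subvarieties of smaller dimension, so it has measure zero (compare \cite{BCh}).

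There is a global counterpart. Let $N$ be prime to $p$, let $\TT$ be the $p$-adic Hecke algebra of level $\Gamma_1(N)$ and all weights, generated by the operators away from $Np$, and put $\fT=(\Spf\TT)^{\mathrm{rig}}$. Let $\fT_0\subset\fT$ be the locus where $0$ is a Hodge--Tate--Sen weight. It contains the classical points and is a smooth surface near each cusp form of weight at least $2$. This is the surface in which Gouv\^ea and Mazur drew the fern.

\begin{theorem}\label{intro2}
Let $\cZ(N)\subset\fT_0(\Qp)$ be the $p$-adic closure of the set of cuspidal eigenforms of level $\Gamma_1(N)$ and weight at least $2$ with eigenvalues in $\Zp$. Then $\cZ(N)$ has positive measure and is nowhere dense in $\fT_0(\Qp)$. At each such eigenform whose Galois representation is not split at $p$, it has a density, which lies strictly between $0$ and $1$.
\end{theorem}

\begin{corollary}\label{intro3}
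For every $p$ there are primes $\ell_1,\ell_2$ and a constant $c>0$ with the following property. For all $m\ge1$, as $f$ runs over the normalized cuspidal eigenforms of level one with coefficients in $\Zp$, the pair $(a_{\ell_1}(f),a_{\ell_2}(f))$ takes at least $cp^{2m}$ values modulo $p^m$.
\end{corollary}

A single Coleman family gives only about $p^m$ values.

Both theorems come from a description of the closure near a generic crystalline point, Theorem \ref{main}. Let $T^2-aT+b$ be the characteristic polynomial of Frobenius at that point. Once one Sen weight is fixed to be $0$, the normal space to the crystalline locus is a plane. It has canonical coordinates $(\dot\kappa,\xi)$, where $\dot\kappa$ is the derivative of the other weight. Put
\begin{equation}\label{form}
q=\frac{(p-1)^2\,b\,\dot\kappa^2-p\,\xi^2}{(p+1)^2\,b-p\,a^2}.
\end{equation}
Under magnification, the closure converges in measure to the cone on which $q$ is a square in $\Qp$.

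Here is how the proof goes. We restrict the $(\varphi,\Gamma)$-module to an annulus lying between two consecutive circles of zeros of $t=\log(1+X)$. There the Lie algebra of $\Gamma$ defines a connection, which is trivial at a crystalline point. At a nearby point the connection is small, and $q$ is the leading term of the discriminant of its exponents. If $q$ is not a square, then the connection has no horizontal sections, and this persists under perturbation. This produces the holes in the closure.

The positive result takes three steps. First, a small divisor argument makes the connection constant whenever the difference $\delta$ of the two exponents is Diophantine, and shows that $\delta$ is a Lipschitz coordinate. Second, we keep $\delta$ fixed and move the weight slightly, so that one exponent becomes a very negative integer. We prove that this condition, on a single annulus, forces the representation to have a crystalline period. This is the key point. It is analogous to the classical reducibility criterion for the hypergeometric equation, and it follows from the Euler characteristic formula and duality. Third, we move along the resulting trianguline family to a crystalline point. The slopes of these families tend to infinity, but we never need to bound their radii.

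We now recall earlier work. Mazur \cite{Maz} presented the fern as a point-set topological configuration, and Gouv\^ea--Mazur \cite{GM} used it to prove Zariski density of modular points. Local versions are due to Colmez \cite{Col} and Kisin \cite{Kis2} in dimension two, and to Chenevier \cite{Che} and Nakamura \cite{Nak} in higher dimension. B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{BIP} settled the local Zariski problem for $\GL_d$ in full. These results leave open how large the $p$-adic closure is.

A limit of crystalline representations with bounded weights is crystalline, by Berger \cite{Ber2}; see Gao \cite{Gao} for slowly growing weights. Particular non-crystalline limits were studied by Coleman--Stein \cite{CS} and Chitrao--Ghate--Yasuda \cite{CGY}. Kiming--Rustom--Wiese \cite{KRW} conjectured that a fixed level has finitely many eigenforms modulo $p^m$, and Corollary \ref{intro3} bounds their number from below. Bao--Bergdall--Levin \cite{BBL} have recently described how the modular points of one weight are distributed among the components of a crystalline deformation space.

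Three of our tools are borrowed. Exponents of connections on $p$-adic annuli are due to Christol--Mebkhout \cite{CM}, although we need none of their theorems. The iteration in Lemma \ref{kam} is an ultrametric version of the KAM scheme that Dinaburg--Sinai \cite{DS} used for quasi-periodic Schr\"odinger operators; see Herman--Yoccoz \cite{HY} for non-archimedean small divisors. Computing $\varphi$-cohomology on a fundamental domain is familiar from \cite{KL}.

We treat only dimension two over $\Qp$, which is the setting of the original fern. In higher dimension with regular weights, the exponents supply fewer parameters than the method needs, and we do not determine whether the closure has positive measure.

\subsection{Notation}
Let $L/\Qp$ be a finite extension with ring of integers $\cO$. We write $|\cdot|$ for the $p$-adic absolute value and $|\cdot|_\infty$ for the real one. Vectors and matrices carry the maximum norm, and $\disc M=(\tr M)^2-4\det M$. The cyclotomic character $\chi$ has Sen weight $1$. We write $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)=\Delta\times\gamma^{\Zp}$ with $\Delta$ finite. For a $\Gamma$-module $W$ over $L$, the groups $H^i(\Gamma,W)$ are the kernel and cokernel of $\gamma-1$ on $W^\Delta$.

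For an interval $I\subset(0,\infty)$, let $\cR^I$ be the ring of analytic functions over $L$ on the annulus $v_p(X)\in I$. For $f=\sum [f]_kX^k$ we put $|f|_s=\max_k|[f]_k|p^{-ks}$ and $\res_I(f\,dX/X)=[f]_0$. If $I$ is compact, $\|f\|=\max_{s\in I}|f|_s$. The Robba ring is $\cR$. Its operators $\varphi$ and $\Gamma$ raise $1+X$ to the powers $p$ and $\chi$. We put
\[
t=\log(1+X),\qquad \theta=X\frac{d}{dX},\qquad r_n=v_p(\zeta_{p^n}-1).
\]
On a $(\varphi,\Gamma)$-module, $\psi$ is the usual left inverse of $\varphi$, and $\nabla$ is the action of $1\in\operatorname{Lie}\Gamma$. Where $t$ is invertible we set $\theta=\frac{X}{(1+X)t}\nabla$, which extends the operator $\theta$ on functions. The rank one module attached to a character $\tau$ of $\Qp^\times$ is $\cR(\tau)$.

\section{Small connections on an annulus}

This section contains the small divisor estimates. Fix an open interval $I=(s_1,s_2)$ with closure $\overline I$, and a larger compact interval $I^+=[s_1-\sigma,s_2+\sigma]\subset(0,\infty)$. All endpoints are rational.

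\begin{lemma}\label{kam}
Let $0<\eta<1$. There exist $\varepsilon>0$ and a map $\Lambda$ from the ball $\|A\|\le\varepsilon$ in $M_2(\cR^{I^+})$ to $M_2(L)$, with $\Lambda(0)=0$, such that:
\begin{enumerate}
\item the map $A\mapsto\Lambda(A)-[A]_0$ is $\eta$-Lipschitz;
\item if $\|(k+\ad\Lambda(A))^{-1}\|\le|k|_\infty^4$ for all integers $k\neq0$, then there is $g\in\GL_2(\cR^{\overline I})$ with $\|g-1\|\le\eta$ and $\theta g+Ag=g\Lambda(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ne0$ and $\Lambda\in M_2(L)$, let $G_k(\Lambda)=(k+\ad\Lambda)^{-1}$ if this inverse exists and has norm at most $|k|_\infty^4$. Otherwise let $G_k(\Lambda)=0$. If $\|\Lambda-\Lambda'\|<|k|_\infty^{-4}$, the geometric series shows that $\Lambda$ and $\Lambda'$ fall under the same case. It follows that $G_k$ is $|k|_\infty^8$-Lipschitz.

For $j\ge0$, let $\|\cdot\|_j$ be the norm on the interval $[s_1-\frac{\sigma}{j+1},s_2+\frac{\sigma}{j+1}]$. Choose $C\ge1$ with $p^{-C\sigma}\le\eta$, and put $K_j=C(j+1)(j+2)$. Write $f^{>K}$ for the sum of the terms of $f$ with $|k|_\infty>K$. Then $\|f^{>K_j}\|_{j+1}\le\eta\|f\|_j$. Choose $\varepsilon$ such that
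\begin{equation}\label{eps}
\varepsilon\eta^jK_j^8\le\eta\qquad\text{for all }j\ge0.
\end{equation}

Start with $A_0=A$. Given $A_j$, put $\Lambda_j=[A_j]_0$ and $B_j=A_j-\Lambda_j$, and define
\[
u_j=-\sum_{0<|k|_\infty\le K_j}G_k(\Lambda_j)([B_j]_k)\,X^k,\qquad
E_j=(1+u_j)^{-1}\bigl(B_j^{>K_j}+B_ju_j\bigr),
\]
and $A_{j+1}=\Lambda_j+E_j$. By induction and \eqref{eps},
\[
\|B_j\|_j\le\varepsilon\eta^j,\qquad \|u_j\|_j\le\varepsilon\eta^jK_j^4\le\eta,\qquad \|E_j\|_{j+1}\le\varepsilon\eta^{j+1}.
\]
We set $\Lambda(A)=\lim\Lambda_j=[A]_0+\sum_j[E_j]_0$.

Run the same iteration for $A'$, and let $\beta=\|A-A'\|$. Suppose that $\|\Lambda_j-\Lambda'_j\|\le\beta$ and $\|B_j-B_j'\|_j\le\beta\eta^j$, as holds for $j=0$. Then $\|u_j-u_j'\|_j\le K_j^8\beta\eta^j$, and so
\[
\|E_j-E'_j\|_{j+1}\le\max\bigl(\beta\eta^{j+1},\ \varepsilon\eta^j\cdot K_j^8\beta\eta^j\bigr)\le\beta\eta^{j+1}.
\]
This continues the induction and proves (1).

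Assume the hypothesis of (2). Since $\|\Lambda(A)-\Lambda_j\|\le\varepsilon\eta^{j+1}<K_j^{-4}$, each $G_k(\Lambda_j)$ occurring in $u_j$ is a true inverse. Hence $\theta u_j+[\Lambda_j,u_j]+B_j=B_j^{>K_j}$, that is,
\[
\theta(1+u_j)+A_j(1+u_j)=(1+u_j)A_{j+1}.
\]
The product $g=(1+u_0)(1+u_1)\cdots$ converges on $\overline I$ and has the required properties.
\end{proof}

Define the set of Diophantine numbers
\[
\Dio=\{\delta\in\Zp\setminus\{0\}:\ |\delta-k|\ge|k|_\infty^{-3}\text{ for all integers }k\ne0\}.
\]
It is stable under $\delta\mapsto-\delta$ and contains no integer.

\begin{lemma}\label{dio}
The proportion of $p^m\Zp$ that lies outside $\Dio$ is $O(p^{-2m})$.
\end{lemma}

\begin{proof}
If $\delta\in p^m\Zp$ and $p^m\nmid k$, then $|\delta-k|=|k|\ge|k|_\infty^{-1}$. The remaining $k$ remove a set of measure at most $\sum_{j\neq0}|p^mj|_\infty^{-3}$.
\end{proof}

\begin{lemma}\label{nosol}
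Let $M\in M_2(L)$ have no eigenvalue in $\Qp$. There is $\eta>0$ such that $\theta+A$ is injective on $(\cR^{I^+})^2$ whenever $\|p^{-m}A-M\|<\eta$ for some $m$.
\end{lemma}

\begin{proof}
The function $x\mapsto\|(x+M)^{-1}\|$ is continuous on $\Qp$ and tends to $0$ at infinity. Let $\eta^{-1}$ be an upper bound for it. The operator $p^{-m}\theta+M$ acts on the coefficient of $X^k$ by $p^{-m}k+M$. Thus $\|(p^{-m}\theta+M)f\|\ge\eta\|f\|$, and a perturbation of norm less than $\eta$ is still injective.
\end{proof}

\section{Families through a crystalline point}\label{sec_family}

\begin{definition}
A two-dimensional crystalline representation of $G_{\Qp}$ is \emph{generic} if its Hodge--Tate weights are distinct, it is not a direct sum of two characters, and the ratio of its Frobenius eigenvalues is not $p^{\pm1}$.
\end{definition}

Let $\BB$ be a closed polydisc over $L$ centred at $0$, with tangent space $L^e$. Let $V$ be a free family of two-dimensional representations of $G_{\Qp}$ over $\BB$. Throughout Sections \ref{sec_family}--\ref{sec_main} we assume:
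\begin{itemize}
\item the Sen polynomial of $V$ is $T(T-\kappa)$, with $\kappa\in\cO(\BB)$;
\item the fibre $V_0$ is crystalline and generic, and $\kappa(0)=-w<0$.
\end{itemize}
We shrink $\BB$ whenever it is convenient. In particular, we assume that $\kappa$ is a unit and that
\begin{equation}\label{det}
\det V=\chi^{-w}\exp\bigl((\kappa+w)\log\chi\bigr)\quad\text{on inertia.}
\end{equation}
Let $\dot\kappa$ be the differential of $\kappa$ at $0$. Write $\Dcr=\Dcr(V_0)$. Let $\Phi$ be its Frobenius, with trace $a$ and determinant $b$, and let $\Fil^w\subset\Dcr$ be the Hodge line. The condition on the eigenvalues says that $(p+1)^2b\ne pa^2$.

\subsection{The connection}
For small $r$, the family $V$ has a $(\varphi,\Gamma)$-module $\bD$ over the product of $\BB$ with the annulus $0<v_p(X)\le r$, compatible with base change \cite{BC}, \cite[Theorem 2.2.17]{KPX}. We denote its fibres by $D_y$, and use superscripts for sections over subannuli. We take $r$ so small that two further properties hold. First, $\gamma-1$ is bijective on the $\Delta$-invariants of $(t\bD^{(0,s]})^{\psi=0}$ for all $s\le r$ \cite[Theorem 3.1.1]{KPX}. This passes to the fibres. Second, by \cite[\S3]{Ber1},
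\[
\Dcr=(D_0^{(0,r]})^\Gamma,\qquad D_0^{(0,r]}[1/t]=\cR^{(0,r]}[1/t]\otimes_L\Dcr.
\]

Fix $n\ge2$ with $r_{n-1}\le r$, and choose intervals $I=(s_1,s_2)\subset I^+\subset(r_n,r_{n-1})$ as in the previous section. Put $J=(s_1/p,s_2)$. The annulus of $J$ has the annuli of $I$ and $I/p$ as its two ends. The zeros of $t$ on it are the points $\zeta-1$, with $\zeta$ a primitive $p^n$-th root of unity.

After shrinking $\BB$, we may fix a basis of $\bD^{\overline J}$, and a basis $\be$ of $\bD^{I^+}$ which specializes at $0$ to a basis of $\Dcr$. Define the matrix $A(y)\in M_2(\cR^{I^+})$ by $\theta\be=\be A(y)$. It is analytic in $y$, and $A(0)=0$. Put
\[
M(v)=[\partial_vA(0)]_0\in\End(\Dcr),\qquad v\in L^e.
\]

\begin{lemma}\label{extend}
A finite-dimensional subspace $W\subset D_y$ with $\varphi(W)=W$ lies in $D_y^{(0,r]}$. The same holds for $D_y^\vee$, and for the pullback of $\bD$ to an Artinian point of $\BB$.
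\end{lemma}

\begin{proof}
The space $W$ is defined on $(0,s]$ for some $s$. Since $W=\psi(W)$, it is then defined on $(0,\min(ps,r)]$. Now repeat.
\end{proof}

\begin{lemma}\label{trace}
For $y\in\BB(L)$ we have $[\tr A(y)]_0=p^{n-1}(\kappa(y)+w)$ and $(D^J_y/t)^\Gamma\ne0$.
\end{lemma}

\begin{proof}
For a unit $f$ of $\cR^{I^+}$, the number $[\theta f/f]_0$ is the degree of the dominant monomial of $f$. It is an integer, and equals $p^{n-1}$ for $f=t$. The rank one module $\det D_y$ has a basis which is a $\varphi$-eigenvector and on which $\nabla$ acts by $\kappa(y)$. This basis is defined on $(0,r]$, by the proof of Lemma \ref{extend}. Hence $[\tr A(y)]_0-p^{n-1}\kappa(y)\in\Z$. This expression is analytic in $y$, so it is constant, and we evaluate it at $y=0$.

On $\bD^J/t$ the operator $\nabla$ is the Sen operator. Its kernel is therefore a line bundle on $\BB\times\operatorname{Sp}\Qp(\zeta_{p^n})$. The subgroup of $\Gamma$ fixing $\zeta_{p^n}$ acts on this line bundle by a character of finite order, which is locally constant on the base. The character is trivial above $y=0$, where the line is generated by an element of $\Dcr$. So it is trivial everywhere, and Hilbert's Theorem 90 gives a non-zero invariant vector in each fibre.
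\end{proof}

\subsection{The quadratic form}
Cup product with $\log\chi$ identifies $\Fil^0\End(\Dcr)$ with $H^1(G_{\Qp},B^+_{\mathrm{dR}}\otimes\ad V_0)$ \cite[II.1.2.3]{Kato}. This gives the dual exponential map, whose kernel is $H^1_g$. The condition on the Frobenius eigenvalues implies that $H^2(G_{\Qp},\ad V_0)=0$ and that $H^1_g=H^1_f$ has codimension $3$ \cite[Corollary 3.8.4]{BK}. We therefore have an isomorphism
\begin{equation}\label{expstar}
\exp^*:H^1(G_{\Qp},\ad V_0)/H^1_f\xrightarrow{\ \sim\ }\Fil^0\End(\Dcr).
\end{equation}
This does not use that $V_0$ is non-split. For $v\in L^e$, let $\nu(v)$ be the image under $\exp^*$ of the first order deformation in the direction $v$.

We can compute $\nu(v)$ on the $(\varphi,\Gamma)$-module. Trivialize the first order deformation of $D_0^{(0,r]}$ as a module, and write its operator $\nabla$ as $\nabla+\epsilon U$. Here $U$ is an endomorphism of $D_0^{(0,r]}$, which we view in $\cR^{(0,r]}[1/t]\otimes\End(\Dcr)$. A change of trivialization alters $U\,dt/t$ by an exact form. The localization map to $B_{\mathrm{dR}}$ is given by $X\mapsto\zeta e^{t/p^n}-1$ on functions and by $\Phi^{-n}$ on $\Dcr$ \cite{Ber1}. Modulo the image of $\nabla$, the localization of $U$ equals its coefficient of $t^0$, and this coefficient is $\nu(v)$. Thus, for each primitive $p^n$-th root of unity $\zeta$,
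\begin{equation}\label{localres}
\res_{X=\zeta-1}(U\,dt/t)=\Ad\Phi^n(\nu(v)).
\end{equation}
Reduction modulo $t$ shows that $\nu(v)$ acts on the two graded pieces of $\Dcr$ by the derivatives of the corresponding Sen weights. The weight $0$ is constant in our family. Hence
\[
\nu(v)\in P:=\Hom(\Dcr,\Fil^w),\qquad \tr\nu(v)=\dot\kappa(v).
\]

\begin{definition}
The family $V$ is \emph{versal} if $\nu:L^e\to P$ is surjective. We put $\xi(v)=\tr\bigl(\nu(v)(2\Phi-a)\bigr)$, and define the quadratic form $q$ on $L^e$ by \eqref{form}.
\end{definition}

\begin{proposition}\label{formula}
We have $\tr M(v)=p^{n-1}\dot\kappa(v)$ and $\disc M(v)=p^{2n-2}q(v)$. If $V$ is versal, then $\dot\kappa$ and $\xi$ are linearly independent.
\end{proposition}

\begin{proof}
By definition $M(v)=\res_I(U\,dt/t)$. Since $\varphi$ commutes with $\nabla$, the form $(\varphi(U)-U)\,dt/t$ is exact. Pullback by $\varphi$ fixes $dt/t$ and multiplies residues on annuli by $p$. Therefore $\res_{I/p}(U\,dt/t)=p\Ad\Phi(M(v))$. The residue theorem on the annulus of $J$, together with \eqref{localres}, gives
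\[
(p\Ad\Phi-1)M(v)=p^{n-1}(p-1)\Ad\Phi^n(\nu(v)).
\]
So $M(v)$ is conjugate to $p^{n-1}M'$, where $M'=(p-1)(p\Ad\Phi-1)^{-1}\nu$ and $\nu=\nu(v)$.

We claim that $\tr M'=\dot\kappa$ and $\disc M'=q$. These are identities of rational functions in a matrix $\Phi$ and a matrix $\nu$ of determinant zero. We may therefore check them for $\Phi=\operatorname{diag}(\alpha,\beta)$. In that case $M'$ has the same diagonal as $\nu$, which gives the trace. Using $\nu_{12}\nu_{21}=\nu_{11}\nu_{22}$, we find
\[
\det M'=\nu_{11}\nu_{22}\Bigl(1-\frac{(p-1)^2b}{(p+1)^2b-pa^2}\Bigr)
=\frac{-p\,\nu_{11}\nu_{22}\,(\alpha-\beta)^2}{(p+1)^2b-pa^2}.
\]
Moreover $\xi=(\nu_{11}-\nu_{22})(\alpha-\beta)$, so that $4\nu_{11}\nu_{22}(\alpha-\beta)^2=(a^2-4b)\dot\kappa^2-\xi^2$. Substituting this into $\dot\kappa^2-4\det M'$ gives $q$.

A non-zero nilpotent $\nu\in P$ has $\tr(\nu\Phi)=0$ only if $\Phi$ preserves $\Fil^w$. In that case weak admissibility forces the eigenvalue on $\Fil^w$ to have valuation $w$ and the other to have valuation $0$, and then $V_0$ splits. Hence $\tr\nu$ and $\tr(\nu(2\Phi-a))$ are coordinates on $P$.
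\end{proof}

\section{Integral exponents and crystalline periods}

In this section we fix $y\in\BB(L)$, write $D=D_y$, and make the following assumption.
\begin{itemize}
\item[($*$)] We have $\kappa(y)\in\Zp\setminus\Z$. The module $D^I$ has a basis $e_1,e_2$ such that $e_1$ is $\Gamma$-invariant and $\theta e_2=\lambda e_2$ for some $\lambda\in\Z+\Dio$.
\end{itemize}
Let $e_1^\vee,e_2^\vee$ be the dual basis.

\begin{lemma}\label{ends}
The $\Gamma$-invariants of $D^I$ and of its dual are $Le_1$ and $Le_1^\vee$. The functional
\[
\ell_I(x)=\res_I\bigl(\langle e_1^\vee,x\rangle\,dt/t\bigr)
\]
is $\Gamma$-invariant and induces an isomorphism $H^1(\Gamma,D^I)\cong L$. The same holds on $I/p$ for $\varphi(e_1)$, $\varphi(e_1^\vee)$ and the corresponding functional $\ell_{I/p}$. Finally, $\ell_{I/p}\circ\varphi=p\,\ell_I$.
\end{lemma}

\begin{proof}
The numbers $|k|^{-1}$ for $k\neq 0$, and $|k\pm\lambda|^{-1}$ for all $k$, grow at most polynomially in $|k|_\infty$. Since $I$ is open, $\theta\pm\lambda$ is bijective on $\cR^I$, while $\theta$ has kernel $L$ and image $\{f:[f]_0=0\}$. Thus $\nabla$ on $D^I$ has kernel $Le_1$ and image $\ker\ell_I$. On the dual it has kernel $Le_1^\vee$. This line is $\Gamma$-stable, and pairing with $e_1$ shows that $\Gamma$ acts trivially on it. Since $\Gamma$ preserves residues and $dt/t$, it preserves $\ell_I$.

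Let $\gamma'=\gamma^{p^j}$ with $j$ large. Then $\gamma'-1$ has operator norm at most $p^{-2}$ over every compact subinterval of $I$, for the norms defined by $\be$. So $\gamma'-1$ and $\nabla$ differ by an automorphism of $D^I$ that commutes with $\Gamma$. They have the same kernel and image, and taking invariants under the finite group $\Gamma/\gamma'^{\Zp}$ gives the assertions on $I$.

On $I/p$ we have $|\varphi(X)/X^p-1|<1$. Since $\lambda\in\Zp$, the vector $(\varphi(X)/X^p)^{-\lambda}\varphi(e_2)$ is defined. It is an eigenvector of $\theta$ with eigenvalue $p\lambda$, and with $\varphi(e_1)$ it forms a basis. The numbers $|k\pm p\lambda|^{-1}$ again grow at most polynomially, so the same argument applies. The last identity holds because $\varphi$ has degree $p$.
\end{proof}

For $c\in L^\times$, let $E_c$ be the $(\varphi,\Gamma)$-module $tD$ with Frobenius $c\varphi$. Note that $tD$ and $D$ agree over $I$ and over $I/p$.

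\begin{lemma}\label{domain}
There is a long exact sequence
\[
\cdots\to H^i_{\varphi,\Gamma}(E_c)\to H^i(\Gamma,tD^J)\xrightarrow{\ c\varphi-1\ }H^i(\Gamma,D^{I/p})\to H^{i+1}_{\varphi,\Gamma}(E_c)\to\cdots
\]
\end{lemma}

\begin{proof}
Write $E=E_c$. For $s\le r$, let $C_s$ be the complex $c\varphi-1:E^{(0,s)}\to E^{(0,s/p)}$. The restriction $C_s\to C_{s/p}$ is homotopic to the map $c\varphi$. That map is injective, and the terms of its cokernel are kernels of $\psi$. By the choice of $r$, they have no $\Gamma$-cohomology. Passing to the limit over $s$, we see that the $\Gamma$-hypercohomology of $C_{s_2}$ is $H^*_{\varphi,\Gamma}(E)$.

The intervals $J/p^j$ for $j\ge0$ cover $(0,s_2)$. Consecutive ones meet in $I/p^{j+1}$, and there are no other overlaps. Open annuli are Stein, so the \v{C}ech sequence
\[
0\to E^{(0,s_2)}\to\prod_{j\ge0}E^{J/p^j}\to\prod_{j\ge1}E^{I/p^j}\to0
\]
is exact. There is a similar sequence for $E^{(0,s_2/p)}$, in which the first factor of each product is omitted. The map $c\varphi-1$ from the first sequence to the second is surjective on both products, with kernels $E^J$ and $E^{I/p}$. Hence $C_{s_2}$ is $\Gamma$-equivariantly quasi-isomorphic to $c\varphi-1:E^J\to E^{I/p}$.
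\end{proof}

\begin{proposition}\label{period}
Either $e_1$ extends to a $\Gamma$-invariant $\varphi$-eigenvector in $D^{(0,r]}$, or $e_1^\vee$ extends to one in $(D^\vee)^{(0,r]}$.
\end{proposition}

\begin{proof}
Suppose first that there is a non-zero $x\in(D^J)^\Gamma$. By Lemma \ref{ends} we may scale it so that $x=e_1$ on $I$. Then $x=\alpha^{-1}\varphi(e_1)$ on $I/p$ for some $\alpha\in L^\times$. The sections $\alpha^{-j}\varphi^j(x)$ on $J/p^j$ glue to an eigenvector. By Lemma \ref{extend} the first alternative holds.

Now suppose that $(D^J)^\Gamma=0$. The Euler characteristic of $E_c$ is $-2$ by Liu's theorem \cite{Liu}. So Lemmas \ref{ends} and \ref{domain} give
\[
\dim H^1(\Gamma,tD^J)=2.
\]
Consider the functionals $\ell_I$ and $\ell_{I/p}$ on this plane. Both are non-zero, because they are continuous and $\Gamma$-invariant, and $tD^J$ is dense in $D^I$ and in $D^{I/p}$. Both vanish on the image of the connecting map
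\[
(D^J/t)^\Gamma\to H^1(\Gamma,tD^J),
\]
since classes in that image are represented by $(\gamma-1)x$ with $x\in D^J$. The connecting map is injective, and its source is non-zero by Lemma \ref{trace}. The two functionals are therefore proportional.

Choose $c\in L^\times$ with $cp\,\ell_I=\ell_{I/p}$. In Lemma \ref{domain} the map $c\varphi-1$ is then zero on $H^1$, so $H^2_{\varphi,\Gamma}(E_c)\ne0$. By duality \cite{Liu}, $H^0_{\varphi,\Gamma}(E_c^\vee(\chi))\neq0$. But $E_c^\vee(\chi)$ is an unramified twist of $D^\vee$. So $D^\vee$ contains a non-zero $\Gamma$-invariant $\varphi$-eigenvector. It is defined on $(0,r]$ by Lemma \ref{extend}, and restricts to a non-zero multiple of $e_1^\vee$ by Lemma \ref{ends}.
\end{proof}

Using the basis $\be$ to view $\partial_vA(y)$ as an endomorphism of $D^I$, define a linear form on $L^e$ by
\[
\mu_y(v)=\bigl[\langle e_1^\vee,\partial_vA(y)\,e_1\rangle\bigr]_0.
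\]

\begin{proposition}\label{approx}
Suppose that the first alternative of Proposition \ref{period} holds, and that $\mu_y$ and $d\kappa_y$ are linearly independent. Then $y$ is a limit of points $y'\in\BB(L)$ such that $V_{y'}$ is crystalline and $\kappa(y')$ is a negative integer.
\end{proposition}

\begin{proof}
We keep the name $e_1$ for the eigenvector. Let $\tau_0$ be the unramified character whose value at $p$ is its eigenvalue. No Sen weight of $D$ is a negative integer, so $e_1$ is not divisible by $t$. It therefore spans a saturated submodule $\cR(\tau_0)$, and the quotient has weight $\kappa(y)\notin\Z$. A rank one module has non-zero $\Gamma$-invariants only if its weight lies in $\Z_{\le0}$. Hence $D^\Gamma=Le_1$ and $D^\vee(\chi)^\Gamma=0$. By \cite{Liu}, the cohomology of $D(\tau_0^{-1})$ has dimensions $1,3,0$.

Let $\mathcal T$ be the two-dimensional space of characters $\tau$ of $\Qp^\times$. The cohomology of $\bD(\tau^{-1})$ is a perfect complex on $\BB\times\mathcal T$, compatible with base change \cite[Theorems 4.4.2 and 4.4.3]{KPX}. Near $(y,\tau_0)$ it is represented by a single map from a free module of rank $1$ to one of rank $3$. Let $Y$ be the zero locus of this map. Then $\dim Y\ge e-1$ at $(y,\tau_0)$. An Artinian point centred at $(y,\tau_0)$ lies in $Y$ exactly when $e_1$ lifts to a $\tau$-eigenvector over it.

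At such an Artinian point, the weight of $\tau$ is a nilpotent root of $T(T-\kappa)$. It is thus zero, and $\tau$ is unramified. It follows that $\tau$ is unramified on a neighbourhood of $(y,\tau_0)$ in $Y$.

Let $(v,\dot\tau)$ be a tangent vector to $Y$, and let $e_1+\epsilon e'$ be the corresponding $\Gamma$-invariant eigenvector. If $v=0$, then $e'\in D^\Gamma=Le_1$, and so $\dot\tau=0$. In general the eigenvector is defined on $I$ by Lemma \ref{extend}, and there it satisfies $\theta e'+\partial_vA(y)e_1=0$. Pairing with $e_1^\vee$ and taking constant terms gives $\mu_y(v)=0$. The tangent space of $Y$ therefore injects into $\ker\mu_y$, which has dimension $e-1$. So $Y$ is smooth at $(y,\tau_0)$ with tangent space $\ker\mu_y$, and $\kappa$ is a submersion on $Y$ there.

Since $\kappa(y)\in\Zp$, we can find points $(y',\tau')\in Y(L)$ tending to $(y,\tau_0)$ with $\kappa(y')=-w'$, where $w'$ is an integer, $w'\to+\infty$ and $w'\equiv w\pmod{2(p-1)}$. The valuation $s=v_p(\tau'(p))$ stays constant. Take $w'>2|s|+1$.

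The submodule $\cR(\tau')\subset D_{y'}$ is saturated. Otherwise its saturation would be $t^{-w'}\cR(\tau')$, which has negative slope, whereas $D_{y'}$ is \'etale. By \eqref{det} the quotient $\cR(\tau'')$ is crystalline of weight $-w'$. The character $\tau'/\tau''$ has weight $w'$, and its value at $p$ has valuation $2s\ne w'-1$. Thus $H^1_{\varphi,\Gamma}(\cR(\tau'/\tau''))$ is one-dimensional \cite[Th\'eor\`eme 0.2]{Col}. Its subspace of crystalline extensions is also one-dimensional \cite[\S1.4]{Ben}. Hence $V_{y'}$ is crystalline.
\end{proof}

\section{The closure near a crystalline point}\label{sec_main}

Let $Z\subset\BB(L)$ be the closure of the set of points $y\in\BB(L)$ such that $V_y$ is crystalline and $\kappa(y)$ is a negative integer.

\begin{theorem}\label{main}
Assume that $V$ is versal, and let $v_0\in L^e$.
\begin{enumerate}
\item Suppose that $\dot\kappa(v_0)\notin\Qp$, or that $q(v_0)$ is not the square of an element of $\Qp$. Then there is a ball $\Omega$ around $v_0$ such that, for large $m$ and all $y\in p^m\Omega$, no twist of $V_y$ by a finite order character of $\Gamma$ is crystalline.
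\item Suppose that $\dot\kappa(v_0)\in\Qp$, that $\xi(v_0)\ne0$, and that $q(v_0)$ is the square of an element of $\Qp^\times$. Then there is an affine isomorphism $x=(x_1,\dots,x_e):L^e\to L^e$, with $x_1(v_0),x_2(v_0)\in\Qp$, which has the following property. For every small ball $\Omega$ around $v_0$ and every large $m$, there is a bijective isometry $\sigma_m:\Omega\to\Omega$ such that, for $v\in\Omega$,
\[
x_1(v)\in\Qp\ \text{ and }\ p^mx_2(v)\in\Dio\quad\Longrightarrow\quad p^m\sigma_m(v)\in Z.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\kappa_m(v)=p^{-m}(\kappa(p^mv)+w)$. As $m\to\infty$, the maps $\kappa_m(v)$ and $p^{-m}A(p^mv)$ tend to $\dot\kappa(v)$ and $\partial_vA(0)$, in Lipschitz norm on bounded sets.

(1) If $\dot\kappa(v_0)\notin\Qp$, then $\kappa(y)\notin\Z$ on $p^m\Omega$, for $\Omega$ small and $m$ large. Otherwise, Proposition \ref{formula} shows that $M(v_0)$ has no eigenvalue in $\Qp$. Let $\eta$ be given by Lemma \ref{nosol} for $M(v_0)$. Choose a matrix $u$ of Laurent polynomials such that
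\[
\|\partial_{v_0}A(0)+\theta u-M(v_0)\|<\eta.
\]
For $y\in p^m\Omega$, let $A'$ be the matrix of $\theta$ in the basis $\be(1+p^mu)$. If $\Omega$ is small and $m$ is large, then $\|p^{-m}A'-M(v_0)\|<\eta$. So $\nabla$ is injective on $D_y^{I^+}$.

On the other hand, a twist by a finite order character of $\Gamma$ changes neither $\varphi$ nor $\nabla$. If such a twist were crystalline, then $D_y[1/t]$ would contain a non-zero finite-dimensional $\varphi$-stable subspace killed by $\nabla$. After multiplying by a power of $t$, Lemma \ref{extend} shows that this subspace is defined on $I^+$. This is a contradiction.

(2) We proceed in four steps.

\emph{Step 1: coordinates.} By Proposition \ref{formula}, the function $\disc$ has an analytic square root $H$ near $M(v_0)$, with $H(M(v_0))\in\Qp^\times$. Since $\xi(v_0)\ne0$, the differentials of $\dot\kappa$ and $H\circ M$ at $v_0$ are independent. Complete them to a basis by linear forms $x_3,\dots,x_e$. Let $x_1=\dot\kappa$, and let $x_2$ be the affine approximation to $H\circ M$ at $v_0$.

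We choose $\Omega$ small, then $\eta$ small in terms of $\Omega$, and then $m$ large. Let $\Lambda$ be the map of Lemma \ref{kam} for $\eta$, and put
\[
\Lambda_m(v)=p^{-m}\Lambda(A(p^mv)),\qquad F_m=(\kappa_m,\ H\circ\Lambda_m,\ x_3,\dots,x_e).
\]
By Lemma \ref{kam}(1), $\Lambda_m-M$ has size and Lipschitz constant $O(\eta)$ on $\Omega$. Hence $x^{-1}\circ F_m-\mathrm{id}$ is a strict contraction on $\Omega$, and its value at $v_0$ is smaller than the radius of $\Omega$. By the contraction principle, $x^{-1}\circ F_m$ is a bijective isometry of $\Omega$. Let $\sigma_m$ be its inverse.

For $v\in\Omega$, put $y(v)=p^m\sigma_m(v)$ and $\Lambda_v=\Lambda(A(y(v)))$. By construction,
\begin{equation}\label{coords}
\kappa(y(v))+w=p^mx_1(v),\qquad \lambda_1-\lambda_2=p^mx_2(v),
\end{equation}
where $\lambda_1,\lambda_2\in L$ are the eigenvalues of $\Lambda_v$, ordered by means of $H$.

\emph{Step 2: reduction to a constant connection.} Suppose that $x_1(v)\in\Qp$ and $\delta:=p^mx_2(v)\in\Dio$. We check the hypothesis of Lemma \ref{kam}(2). If $|k|>\|\Lambda_v\|$, then $\|(k+\ad\Lambda_v)^{-1}\|=|k|^{-1}\le|k|_\infty$. For the other $k\neq 0$, note that $\ad\Lambda_v$ has eigenvalues $0,\pm\delta$. Its spectral projectors are close to those of $\ad M(v_0)$, and so are bounded independently of $m$. The inverse therefore has norm $O(|k|_\infty^3)$. This is at most $|k|_\infty^4$, because $|k|_\infty\ge\|\Lambda_v\|^{-1}$ and $m$ is large.

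We obtain $g$ with $\|g-1\|\le\eta$ such that $\theta$ has matrix $\Lambda_v$ in the basis $\be g$. Since $[\theta\det g/\det g]_0=0$, we have $\tr\Lambda_v=[\tr A(y(v))]_0$. Lemma \ref{trace} and \eqref{coords} now give
\begin{equation}\label{exponent}
2\lambda_1=p^{n-1}\bigl(\kappa(y(v))+w\bigr)+\delta=p^{n-1+m}x_1(v)+\delta.
\end{equation}
In particular, $\lambda_1$ is an element of $\Zp$ of size $O(p^{-m})$.

Now vary $x_1(v)$ in $\Qp$ and keep the other coordinates fixed. Then $\delta$ does not change, so \eqref{exponent} remains valid. An arbitrarily small variation makes $\lambda_1=-h$, where $h$ is an arbitrarily large positive multiple of $p-1$. Since $Z$ is closed and $v\mapsto y(v)$ is continuous, it suffices to prove that $y=y(v)$ lies in $Z$ in this case.

\emph{Step 3: condition $(*)$.} Let $u_1,u_2$ be eigenvectors of $\Lambda_v$, and put
\[
e_1=X^h\,\be gu_1,\qquad e_2=\be gu_2.
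\]
Then $\theta e_1=0$ and $\theta e_2=(-h-\delta)e_2$. Since $\delta\notin\Z$, equation \eqref{exponent} shows that $\kappa(y)\in\Zp\setminus\Z$.

The line $Le_1$ is the kernel of $\nabla$ on $D_y^I$, so $\Gamma$ acts on it by a character of finite order. Let $\gamma'$ be $\gamma$ or a generator of $\Delta$. Its matrix in the basis $\be$ is $1+O(p^{-m})$. Both $g$ and $\gamma'(g)$ are within $\eta$ of $1$. Moreover $(\gamma'(X)/X)^{p-1}\in1+(p,X)\Zp[[X]]$ and $|h|=O(p^{-m})$, so $(\gamma'(X)/X)^h$ tends to $1$ uniformly as $m\to\infty$. The eigenvalue of $\gamma'$ on $e_1$ is thus a root of unity within $p^{-2}$ of $1$, and it equals $1$. This proves $(*)$.

\emph{Step 4: conclusion.} We first exclude the second alternative of Proposition \ref{period}. Suppose that $e_1^\vee$ extends to an eigenvector $f$. Measure $f$ using the fixed basis of $\bD^{\overline J}$. The function $s\mapsto\log_p|f|_s$ is convex on $J$. On $I$, the coordinates of $f$ with respect to $\be$ are $X^{-h}u_1^\vee g^{-1}$, where $u_1^\vee$ is a constant covector. On $I/p$, the section $f$ is a constant multiple of $\varphi(e_1^\vee)$. Hence there are $c_1,c_2\in\mathbb R$ with
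\[
\log_p|f|_s=hs+c_1+O(1)\ \text{ on }I,\qquad \log_p|f|_s=phs+c_2+O(1)\ \text{ on }I/p.
\]
The error terms come from changes of basis defined over all of $\BB$, so they do not depend on $y$ or $h$. Since $I/p$ lies to the left of $I$, convexity gives $ph\le h+O(1)$. This is false for large $h$. So the first alternative holds.

Finally, let $\pi$ be the projector of $\Lambda_v$ onto $Lu_1$. Then
\[
\mu_y(v')=\bigl[\tr\bigl(\pi\,g^{-1}\,\partial_{v'}A(y)\,g\bigr)\bigr]_0.
\]
With our choices of $\Omega$, $\eta$ and $m$, this form is as close as we like to $\tr(\pi_0M(v'))$, where $\pi_0$ is the corresponding projector of $M(v_0)$. The latter form is the differential at $v_0$ of the eigenvalue $\frac12(p^{n-1}\dot\kappa+H\circ M)$, so it is independent of $\dot\kappa$. Also $d\kappa_y$ is close to $\dot\kappa$. Thus $\mu_y$ and $d\kappa_y$ are independent, and Proposition \ref{approx} shows that $y\in Z$.
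\end{proof}

\begin{corollary}\label{cone}
Assume that $V$ is versal and $L=\Qp$. As $m\to\infty$, the sets $Z_m=\{v\in\Zp^e:p^mv\in Z\}$ converge in measure to
\[
\mathcal C=\{v\in\Zp^e:\ q(v)\text{ is a square in }\Qp\}.
\]
The Haar measure of $\mathcal C$, which is thus the density of $Z$ at $0$, lies strictly between $0$ and $1$.
\end{corollary}

\begin{proof}
The set $\{q\xi=0\}$ has measure zero. Let $v_0$ lie outside it, and let $\Omega$ be a small ball around $v_0$. If $v_0\notin\mathcal C$, then $\Omega\cap Z_m$ is empty for large $m$, by Theorem \ref{main}(1). If $v_0\in\mathcal C$, then the measure of $\Omega\setminus Z_m$ tends to $0$, by Theorem \ref{main}(2) and Lemma \ref{dio}. Here we use that a bijective isometry preserves Haar measure. Finitely many such balls cover all of $\Zp^e$ except for a set of arbitrarily small measure. This proves the convergence.

By Proposition \ref{formula}, $q$ is a non-degenerate binary form in the independent variables $\dot\kappa,\xi$. It takes the value $1$ at $(\dot\kappa,\xi)=(\frac{p+1}{p-1},a)$. So it is the norm form of a quadratic \'etale algebra, and its non-zero values form a subgroup of index at most $2$ in $\Qp^\times$. The squares have index at least $4$. Hence $\mathcal C$ and its complement both contain non-empty open sets.
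\end{proof}

\section{Local and global deformation spaces}

\subsection{Crystalline points}

\begin{lemma}\label{genericdense}
Every crystalline point of $\fX^\square_{\rhobar}(L)$ with distinct weights is a limit of generic crystalline points of $\fX^\square_{\rhobar}(L)$.
\end{lemma}

\begin{proof}
The crystalline locus of the given weights is smooth \cite[Theorem 3.3.8]{Kis}. The filtered $\varphi$-module varies in a family over it, so the non-generic points form a closed analytic subset. This subset is nowhere dense, because the benign points of \cite[Lemma 4.2]{Nak} are generic. In a smooth space, the $L$-points outside a nowhere dense analytic subset are dense among all $L$-points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
Every non-empty open subset of $\cZ$ contains a generic crystalline point $\rho_0$, by Lemma \ref{genericdense}. It suffices to show that each neighbourhood of $\rho_0$ meets $\cZ$ in positive measure and is not contained in $\cZ$. After a Tate twist, the weights of $\rho_0$ are $0$ and $-w<0$.

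The space $\fX^\square_{\rhobar}$ is smooth of dimension $8$ at $\rho_0$, and its tangent space surjects onto $H^1(G_{\Qp},\ad\rho_0)$. The two Sen weights are analytic functions near $\rho_0$. By \eqref{expstar}, the locus where the first one vanishes is a smooth hypersurface, and a small polydisc $\BB$ in it carries a versal family. The map
\[
(y,s)\mapsto\rho_y\otimes\exp(s\log\chi)
\]
is a local isomorphism from the product of $\BB$ and a small disc to $\fX^\square_{\rhobar}$.

For small $s\in\Zp$, the character $\exp(s\log\chi)$ is a limit of powers of $\chi$. So $(y,s)\in\cZ$ for all $y\in Z$, and Corollary \ref{cone} gives positive measure. Conversely, if $(y,s)$ is crystalline, then $s\in\Z$, and a twist of $\rho_y$ by a finite order character of $\Gamma$ is crystalline. Theorem \ref{main}(1), applied to any $v_0\notin\mathcal C$, gives open sets arbitrarily near $\rho_0$ that contain no such point.
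\end{proof}

\begin{remark}
Let $\rhobar$ be any two-dimensional residual representation of $G_{\Qp}$. For $L$ large it has a crystalline lift with distinct weights \cite{BIP}, and hence a generic one. Enlarging $L$, we can find $v_0$ with $\dot\kappa(v_0)=0$ and $q(v_0)=1$. Theorem \ref{main}(2) and the argument above then show that the closure of the crystalline points in $\fX^\square_{\rhobar}(L)$ contains a bi-Lipschitz image of $C\times\cO^5$, for a set $C\subset\Zp^3$ of positive measure.
\end{remark}

\subsection{Modular points}
We normalize the Galois representation $\rho_f$ of a cusp form of weight $k$ to have weights $0$ and $1-k$. We use three known results, valid for all $p\nmid N$.
\begin{enumerate}
\item[(G1)] Every irreducible component of $\Spec\TT$ has dimension at least $4$ \cite[Corollary 2.28]{Eme}.
\item[(G2)] For a cuspidal eigenform $f$ of level $N$ and weight at least $2$, we have $H^1_f(\Q,\ad\rho_f)=0$ \cite[Theorem B and \S5]{NT}. The CM case is included, since the CM field is unramified at $p$ and so does not lie in $\Q(\mu_{p^\infty})$.
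\item[(G3)] Let $y\in\fT$ be a point such that $\rho_y$ is absolutely irreducible, and de Rham at $p$ with weights $0$ and $-w'<0$. Then $\rho_y$ comes from a cusp form of weight $w'+1$. Indeed, $\rho_y$ occurs in completed cohomology \cite[\S6.3]{Pan1}, and \cite[Theorem 1.1.2]{Pan2} applies. For $p\ge5$ one may instead use \cite[Theorem 1.0.4]{Pan3}.
\end{enumerate}
A \emph{modular point} will mean a point of $\fT(\Qp)$ given by a cuspidal eigenform of level $\Gamma_1(N)$ and weight at least $2$.

\begin{lemma}\label{global}
Let $f$ be a modular point. It has a neighbourhood in $\fT_0$ which is a two-dimensional polydisc $\BB$, carrying a family of Galois representations for which $\nu:\Qp^2\to P$ is bijective. Every $y\in\BB(\Qp)$ which is crystalline at $p$, with $\kappa(y)$ a negative integer, is a modular point.
\end{lemma}

\begin{proof}
The representation $\rho_f$ is odd and absolutely irreducible. So it is defined over $\Qp$, and near $f$ the pseudorepresentation over $\TT$ comes from a family of absolutely irreducible representations. The tangent space of $\fT$ at $f$ embeds in $H^1(G_{\Q,Np},\ad\rho_f)$.

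At primes $\ell\ne p$ we have $H^1(G_{\Q_\ell},\ad\rho_f)=H^1_f$, by local-global compatibility and genericity of the local components. By (G2), the tangent space therefore embeds in $H^1(G_{\Qp},\ad\rho_f)/H^1_f$. The Frobenius eigenvalues at $p$ have the same complex absolute value, so \eqref{expstar} applies and this quotient has dimension $3$. By (G1), $\fT$ is smooth of dimension $3$ at $f$, and $\exp^*$ identifies its tangent space with $\Fil^0\End(\Dcr)$. The derivative of the first Sen weight is the action on $\Dcr/\Fil^w$. Hence $\fT_0$ is a smooth surface at $f$, with tangent space $P$.

A point $y$ as in the statement comes from a newform by (G3). Its level is prime to $p$ because $\rho_y$ is crystalline. Its level divides $N$ because the classical points of level $N$ are Zariski dense in $\Spec\TT$, and conductors away from $p$ can only drop under specialization.
\end{proof}

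\begin{proof}[Proof of Theorem \ref{intro2}]
Let $f$ be a modular point which is not split at $p$. By Lemma \ref{global}, the family over $\BB$ is versal and $Z=\cZ(N)\cap\BB(\Qp)$. The assertion about densities is then Corollary \ref{cone}.

For positive measure we need one such $f$, and it suffices to find one of level one. Let $f_0$ be the normalized cusp form of weight $12$. If it is not split at $p$, we are done. Otherwise it is ordinary, so $p$ is odd. Its $p$-stabilization of slope $11$ is a $\Qp$-point of the eigencurve, and this point is smooth by (G2) and \cite[Theorem 2.16]{Bel}. The weight map is not constant near it, so it is \'etale at some nearby $\Qp$-point. There are therefore nearby $\Qp$-points of slope $11$ and arbitrarily large integer weight. They are classical \cite{Cole} and old at $p$. The underlying cusp forms of level one are non-ordinary, and hence not split at $p$.

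Finally, suppose that $\cZ(N)$ contains a non-empty open subset $\mathcal U$ of $\fT_0(\Qp)$. Then $\cZ(N)$ has density $1$ at every modular point of $\mathcal U$, so all of these points are split at $p$. Choose one, and take its polydisc $\BB$ with $\BB(\Qp)\subset\mathcal U$. The closed analytic condition $\dim\End_{G_{\Qp}}(V_y)\ge2$ holds on a dense subset of $\BB(\Qp)$, and so on all of $\BB$. Near the centre this dimension is then exactly $2$. Since $\BB$ is reduced, the splitting at the centre lifts to the first order deformation in every direction. So $\nu$ takes values in the diagonal matrices, which contradicts its surjectivity onto $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro3}]
Take $N=1$, and let $f$ be a modular point which is not split at $p$. A first order deformation of $\rho_f$ is determined by its traces of Frobenius. So there are primes $\ell_1,\ell_2$ such that $T_{\ell_1},T_{\ell_2}$ are local coordinates on $\fT_0$ at $f$. By Theorem \ref{intro2}, they map $\cZ(1)$ onto a subset of $\Zp^2$ of some measure $c>0$. This subset meets at least $cp^{2m}$ residue classes modulo $p^m$. Each of these classes is open, so it contains the image of a modular point.
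\end{proof}

\end{document}
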